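\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\setlist{noitemsep}

\title[Non-uniqueness of invariant means]{Non-uniqueness of invariant means for amenable permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

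\begin{abstract}
We prove that, once $\aleph_{2}$ Cohen reals have been added to an arbitrary model of ZFC, every action of an amenable group on a countably infinite set has $2^{\mathfrak{c}}$ invariant means. This settles, for countable sets, a 1981 problem of Rosenblatt and Talagrand: the existence of an amenable group of permutations of $\mathbb{N}$ with a unique invariant mean is independent of ZFC. Foreman had established independence for locally finite groups. We obtain the corresponding result for invariant states of unitary representations as well.
\end{abstract}

\maketitle

\section{Introduction}

By von Neumann's definition, a group is \emph{amenable} if its translation action on itself preserves a finitely additive probability measure, or \emph{mean}, defined on all subsets. Every action of such a group on a non-empty set then has an invariant mean, and one would like to know how many there are. For the translation action of an infinite amenable group, Chou~\cite{Chou} showed that their number is as large as cardinality permits. General actions were taken up by Rosenblatt and Talagrand~\cite{RosenblattTalagrand}, who proved non-uniqueness whenever the group is no larger than the infinite set it acts on, and asked whether an amenable group acting on an infinite set can have just one invariant mean. Krasa~\cite{Krasa} ruled this out for solvable groups.

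It then emerged that the question involves set theory. Assuming the continuum hypothesis, Yang~\cite{Yang} constructed a locally finite group of permutations of $\mathbb{N}$ with a unique invariant mean, and Foreman~\cite{Foreman89,Foreman94} obtained such groups from Martin's axiom. Foreman also proved that no \emph{locally finite} example exists after $\aleph_{2}$ Cohen reals are added to a model of the continuum hypothesis. For amenable groups in general, the following has, to the best of our knowledge, remained open.

\begin{problem}[cf.~\cite{RosenblattTalagrand,Foreman89,Foreman94}]\label{problem}
Is it provable in ZFC that some amenable subgroup of $\Sym(\mathbb{N})$ has exactly one invariant mean on $\mathbb{N}$?
\end{problem}

We answer Problem~\ref{problem} negatively (Corollary~\ref{corollary:independence}). What we actually find, in the Cohen model, is a partition of $\mathbb{N}$ into infinitely many \emph{thick} sets (Definition~\ref{definition:thick}) for each amenable group of permutations. Every piece of such a partition carries an invariant mean, so the number of invariant means is always the largest possible. No assumption on the ground model is needed, and with more Cohen reals the result extends to all infinite sets below any prescribed cardinality (Theorem~\ref{theorem:main}). It also has a counterpart for unitary representations (Theorem~\ref{theorem:unitary}). We do not obtain a single model that excludes sets of all cardinalities, see Remarks~\ref{remarks:scope}.

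The idea of the proof comes from Schneider's theorem on equivariant dissipation~\cite[Theorem~5.1]{Schneider}. There, almost invariance of a measure on a group is exploited \emph{uniformly over all right translates} of a set, and is then played off against the fact that many disjoint sets cannot all be heavy. Schneider's disjoint sets are the left translates of a coset of an open subgroup. Ours are mutually generic sets, and they are made disjoint only on the finitely many points that one F{\o}lner set visits. The choice of the Cohen model is Foreman's. The counting argument takes over the role of local finiteness, and it requires no information on the size or growth of orbits.

Section~\ref{section:thick} explains how thick sets give rise to invariant means and states. Section~\ref{section:disjointness} contains the counting argument, which is a theorem of ZFC. In Section~\ref{section:forcing} we show that several Cohen generic sets can be kept apart while names are being evaluated. These two ingredients are confronted with each other in Section~\ref{section:main}, where we deduce the solution to Problem~\ref{problem}.

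\section{Group actions: thick sets and invariant means}\label{section:thick}

This section collects the standard facts on amenable groups that we are going to use. A comprehensive reference is~\cite{Paterson}. No group in this note carries a topology, and $\mathfrak{c} \defeq 2^{\aleph_{0}}$.

Let $G$ be a group. For a finite subset $F \subseteq G$ and $\epsilon > 0$, a non-empty finite subset $W \subseteq G$ is called \emph{$(F,\epsilon)$-invariant} if $\vert fW \setminus W \vert \leq \epsilon \vert W \vert$ for all $f \in F$. By F{\o}lner's theorem, $G$ is amenable if and only if such a set exists for every pair $(F,\epsilon)$. We direct these pairs by letting $F$ increase and $\epsilon$ decrease. Locally finite groups are amenable, and so are subgroups and quotients of amenable groups.

Suppose that $G$ acts on a set $X$. A \emph{mean} on $X$ is a positive unital linear form $m$ on $\ell^{\infty}(X)$. It is \emph{invariant} if $m(h \circ g) = m(h)$ for all $h \in \ell^{\infty}(X)$ and $g \in G$. We write $\chi_{A}$ for the characteristic function of $A \subseteq X$ and put $m(A) \defeq m(\chi_{A})$.

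\begin{definition}\label{definition:thick}
Let a group $G$ act on a set $X$. A subset $A \subseteq X$ is \emph{thick} if, for every finite subset $F \subseteq G$, there is $x \in X$ with $Fx \subseteq A$.
\end{definition}

Thus $A$ fails to be thick exactly if there are $n \geq 1$ and $f_{1},\ldots,f_{n} \in G$ such that
\begin{displaymath}
	X \, = \, \bigcup\nolimits_{l=1}^{n} f_{l}^{-1}(X \setminus A) .
\end{displaymath}

\begin{lem}\label{lemma:thick}
Let an amenable group $G$ act on a set $X$. If $A \subseteq X$ is thick, then $m(A) = 1$ for some invariant mean $m$ on $X$.
\end{lem}

\begin{proof}
For each pair $i = (F,\epsilon)$, choose an $(F,\epsilon)$-invariant set $W_{i}$ and a point $x_{i} \in X$ with $W_{i}x_{i} \subseteq A$. The mean $m_{i} \colon h \mapsto \vert W_{i} \vert^{-1}\sum_{w \in W_{i}} h(wx_{i})$ satisfies $m_{i}(A) = 1$, and $\vert m_{i}(h \circ f) - m_{i}(h) \vert \leq 2\epsilon \Vert h \Vert_{\infty}$ for $f \in F$. Any weak-$\ast$ cluster point of the net $(m_{i})$ will do.
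\end{proof}

There is an analogue for groups of unitary operators on the complex Hilbert space $\ell^{2}(X)$. We denote by $(\delta_{x})_{x \in X}$ the standard basis, and by $P_{A}$ the orthogonal projection onto $\ell^{2}(A)$ for $A \subseteq X$. A state $\phi$ on the algebra $\mathrm{B}(\ell^{2}(X))$ of bounded operators is \emph{invariant} under a group $G$ of unitaries if $\phi(g^{\ast}Tg) = \phi(T)$ for all $T \in \mathrm{B}(\ell^{2}(X))$ and $g \in G$. These are the invariant means of a representation in the sense of Bekka~\cite{Bekka}.

\begin{lem}\label{lemma:states}
Let $G$ be an amenable group of unitary operators on $\ell^{2}(X)$ and let $A \subseteq X$. If no invariant state $\phi$ satisfies $\phi(P_{A}) = 1$, then there are $n \geq 1$ and $f_{1},\ldots,f_{n} \in G$ such that
\begin{displaymath}
	\sum\nolimits_{l=1}^{n} f_{l}^{\ast}P_{X \setminus A}f_{l} \, \geq \, 1 .
\end{displaymath}
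\end{lem}

\begin{proof}
Assume that there are no such elements. Since repetitions are allowed among the $f_{l}$, no finite sum of conjugates of $P_{X \setminus A}$ by elements of $G$ dominates a positive multiple of the identity. So, for each pair $i = (F,\epsilon)$, we may choose an $(F,\epsilon)$-invariant set $W_{i}$ and then a unit vector $\xi_{i}$ such that the state
\begin{displaymath}
	\phi_{i} \colon T \, \longmapsto \, \vert W_{i} \vert^{-1}\sum\nolimits_{w \in W_{i}} \langle Tw\xi_{i},w\xi_{i} \rangle
\end{displaymath}
satisfies $\phi_{i}(P_{X \setminus A}) \leq \epsilon$. As $\vert \phi_{i}(f^{\ast}Tf) - \phi_{i}(T) \vert \leq 2\epsilon \Vert T \Vert$ for $f \in F$, every weak-$\ast$ cluster point $\phi$ of $(\phi_{i})$ is an invariant state with $\phi(P_{A}) = 1$.
\end{proof}

Infinitely many disjointly supported invariant means produce a great many more.

\begin{lem}\label{lemma:many}
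Let $(A_{j})_{j \in \mathbb{N}}$ be a partition of $X$. If for each $j \in \mathbb{N}$ there is an invariant mean $m_{j}$ with $m_{j}(A_{j}) = 1$, then there are at least $2^{\mathfrak{c}}$ invariant means. The same holds for invariant states, with $P_{A_{j}}$ in place of $A_{j}$.
\end{lem}

\begin{proof}
For an ultrafilter $\mathcal{U}$ on $\mathbb{N}$, the weak-$\ast$ limit $m_{\mathcal{U}} \defeq \lim_{j \to \mathcal{U}} m_{j}$ is invariant. Given $J \subseteq \mathbb{N}$, we have $m_{\mathcal{U}}\bigl(\bigcup_{j \in J} A_{j}\bigr) = 1$ if and only if $J \in \mathcal{U}$. Hence $\mathcal{U} \mapsto m_{\mathcal{U}}$ is injective, and $\mathbb{N}$ carries $2^{\mathfrak{c}}$ ultrafilters. The argument for states is identical.
\end{proof}

\section{Amenable groups: almost invariance vs.~disjointness}\label{section:disjointness}

We now adapt the counting argument from the proof of~\cite[Theorem~5.1]{Schneider}. In that proof, $H$ is an open subgroup of infinite index and $\mu$ is an almost invariant probability measure. The numbers $\mu(fHg)$, with $f$ ranging over a fixed finite set, are then close to $\mu(Hg)$ simultaneously for all $g$. Disjointness of the sets $fHg$ forces $\mu(Hg)$ to be small.

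For an action on a set $X$, a subset $B \subseteq X$ determines the sets $\{ w \in G \mid wx \in B \}$, which are right translates of one another as $x$ runs through an orbit. The first step is again an estimate that is uniform over all these translates.

\begin{lem}\label{lemma:uniform}
Let a group $G$ act on a set $X$, let $B \subseteq X$, and let $f_{1},\ldots,f_{n} \in G$ satisfy $X = \bigcup_{l=1}^{n} f_{l}^{-1}B$. If $W \subseteq G$ is $\bigl(\{ f_{1},\ldots,f_{n} \},\tfrac{1}{2n}\bigr)$-invariant, then
\begin{displaymath}
	\forall x \in X \colon \qquad \sum\nolimits_{w \in W} \chi_{B}(wx) \, \geq \, \tfrac{\vert W \vert}{2n} .
\end{displaymath}
\end{lem}

\begin{proof}
Let $x \in X$. For each $w \in W$, at least one of the points $f_{l}wx$ lies in $B$. Therefore,
\begin{align*}
	\vert W \vert \, \leq \, \sum\nolimits_{l=1}^{n} \sum\nolimits_{v \in f_{l}W} \chi_{B}(vx) \, &\leq \, \sum\nolimits_{l=1}^{n} \left( \vert f_{l}W \setminus W \vert + \sum\nolimits_{w \in W} \chi_{B}(wx) \right) \\
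	&\leq \, \tfrac{\vert W \vert}{2} + n\sum\nolimits_{w \in W} \chi_{B}(wx) . \qedhere
\end{align*}
\end{proof}

The bound in Lemma~\ref{lemma:uniform} depends on $n$ only, and one F{\o}lner set can serve any finite number of sets $B$. Sufficiently many of them must therefore overlap. It will be important that $W$ is fixed before $E$ and $Y$ in the following statement, and that $W$ consists of words in the given elements.

\begin{prop}\label{proposition:overlap}
Let an amenable group $G$ act on a set $X$. Let $n \geq 1$ and let $K$ be a set with $\vert K \vert = 4n$. For $\alpha \in K$, let $B_{\alpha} \subseteq X$ and $f_{\alpha,1},\ldots,f_{\alpha,n} \in G$ satisfy $X = \bigcup_{l=1}^{n} f_{\alpha,l}^{-1}B_{\alpha}$. Then the subgroup generated by all the $f_{\alpha,l}$ has a finite subset $W$ with the following property: whenever $E,Y \subseteq X$ are finite and $\vert Y \vert > 4n\vert E \vert$, some point of $WY \setminus E$ belongs to $B_{\alpha}$ for at least two indices $\alpha \in K$.
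\end{prop}

\begin{proof}
The subgroup generated by $F \defeq \{ f_{\alpha,l} \mid \alpha \in K, \, 1 \leq l \leq n \}$ is amenable, so it contains an $\bigl(F,\tfrac{1}{2n}\bigr)$-invariant set $W$. Let $E,Y \subseteq X$ be finite, and suppose that no point of $WY \setminus E$ belongs to two of the sets $B_{\alpha}$. Then $\sum_{\alpha \in K} \chi_{B_{\alpha}} \leq 1 + 4n\chi_{E}$ on $WY$. Using Lemma~\ref{lemma:uniform} for the first inequality, we get
\begin{align*}
	2\vert W \vert \vert Y \vert \, \leq \, \sum\nolimits_{y \in Y} \sum\nolimits_{\alpha \in K} \sum\nolimits_{w \in W} \chi_{B_{\alpha}}(wy) \, &\leq \, \vert W \vert \vert Y \vert + 4n\sum\nolimits_{w \in W} \vert wY \cap E \vert \\
	&\leq \, \vert W \vert \left( \vert Y \vert + 4n\vert E \vert \right) .
\end{align*}
Hence $\vert Y \vert \leq 4n\vert E \vert$.
\end{proof}

The same count works for unitary operators, at the price of one further error term.

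\begin{prop}\label{proposition:overlap.unitary}
Let $G$ be an amenable group of unitary operators on $\ell^{2}(X)$. Let $n \geq 1$ and let $K$ be a set with $\vert K \vert = 4n$. For $\alpha \in K$, let $B_{\alpha} \subseteq X$ and $f_{\alpha,1},\ldots,f_{\alpha,n} \in G$ satisfy $\sum_{l=1}^{n} f_{\alpha,l}^{\ast}P_{B_{\alpha}}f_{\alpha,l} \geq 1$. Then the subgroup generated by all the $f_{\alpha,l}$ has a finite subset $W$ with the following property: whenever $E,Y,Z \subseteq X$ are finite, $\vert Y \vert > 8n\vert E \vert$ and
\begin{displaymath}
	\forall w \in W \ \forall y \in Y \colon \qquad \Vert P_{X \setminus Z}w\delta_{y} \Vert^{2} \, \leq \, \tfrac{1}{8n} ,
\end{displaymath}
some point of $Z \setminus E$ belongs to $B_{\alpha}$ for at least two indices $\alpha \in K$.
\end{prop}

\begin{proof}
Choose $W$ as in the previous proof. Since $0 \leq v^{\ast}P_{B_{\alpha}}v \leq 1$ for all $v \in G$,
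\begin{displaymath}
	\vert W \vert \, \leq \, \sum\nolimits_{l=1}^{n} \sum\nolimits_{v \in f_{\alpha,l}W} v^{\ast}P_{B_{\alpha}}v \, \leq \, \tfrac{\vert W \vert}{2} + n\sum\nolimits_{w \in W} w^{\ast}P_{B_{\alpha}}w \qquad (\alpha \in K) .
\end{displaymath}
Let $E,Y,Z$ be as in the statement. If no point of $Z \setminus E$ belongs to two of the sets $B_{\alpha}$, then $\sum_{\alpha \in K} P_{B_{\alpha}} \leq 1 + 4nP_{E} + 4nP_{X \setminus Z}$. For each $w \in W$ the vectors $w\delta_{y}$ $(y \in Y)$ are orthonormal, so that $\sum_{y \in Y} \Vert P_{E}w\delta_{y} \Vert^{2} \leq \vert E \vert$. It follows that
\begin{displaymath}
	2\vert W \vert \vert Y \vert \, \leq \, \sum\nolimits_{y \in Y} \sum\nolimits_{\alpha \in K} \sum\nolimits_{w \in W} \Vert P_{B_{\alpha}}w\delta_{y} \Vert^{2} \, \leq \, \vert W \vert \left( \vert Y \vert + 4n\vert E \vert + \tfrac{1}{2}\vert Y \vert \right) ,
\end{displaymath}
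contrary to $\vert Y \vert > 8n\vert E \vert$.
\end{proof}

\section{Cohen forcing: separating conditions}\label{section:forcing}

Our goal in this section is Proposition~\ref{proposition:separation}, which will provide families of sets that avoid the overlaps predicted in Section~\ref{section:disjointness}. For the basics of forcing we refer to~\cite{Kunen}.

By \emph{adding $\lambda$ Cohen reals}, for an infinite cardinal $\lambda$, we mean forcing with the finite partial functions from $\lambda$ to $\mathbb{N}$, ordered by reverse inclusion. This forcing has the countable chain condition, and so preserves cardinals. For each infinite cardinal $\kappa \leq \lambda$ it is isomorphic to
\begin{displaymath}
	\mathbb{P} \, \defeq \, \{ p \mid p \text{ a finite partial function from } \lambda \times \kappa \text{ to } \mathbb{N} \} .
\end{displaymath}
A generic filter on $\mathbb{P}$ yields functions $c_{\alpha} \colon \kappa \to \mathbb{N}$ $(\alpha < \lambda)$, where $c_{\alpha}(x) = p(\alpha,x)$ for any member $p$ of the filter defined at $(\alpha,x)$. Their canonical names are denoted by $\dot{c}_{\alpha}$. A set $D \subseteq \{ q \in \mathbb{P} \mid q \leq p \}$ is \emph{open dense below $p$} if it is closed under extensions and contains an extension of every $q \leq p$. For the rest of this section, fix infinite cardinals $\kappa$ and $\lambda$ with $\kappa^{++} \leq \lambda$.

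We need an easy special case of Hajnal's free set theorem~\cite{Hajnal}.

\begin{lem}\label{lemma:free}
Let $I$ be a set of cardinality $\kappa^{++}$ and let $(S_{\alpha})_{\alpha \in I}$ be a family of sets of cardinality at most $\kappa$. For every integer $k \geq 1$ there is a $k$-element subset $K \subseteq I$ such that $\beta \notin S_{\alpha}$ for any two distinct $\alpha,\beta \in K$.
\end{lem}

\begin{proof}
Recursively choose pairwise disjoint subsets $I_{1},\ldots,I_{k} \subseteq I$ of cardinality $\kappa^{+}$ such that $I_{t} \cap S_{\alpha} = \emptyset$ whenever $\alpha \in I_{s}$ and $s < t$. This is possible because at most $\kappa^{+}$ elements are excluded at each step. Then, for $s = k,k-1,\ldots,1$ in turn, pick $\alpha_{s} \in I_{s} \setminus \bigcup_{t > s} S_{\alpha_{t}}$. The set $K \defeq \{ \alpha_{1},\ldots,\alpha_{k} \}$ has the required property.
\end{proof}

\begin{definition}\label{definition:separating}
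Let $K \subseteq \lambda$ and $E \subseteq \kappa$ be finite and let $j \in \mathbb{N}$. A condition $q \in \mathbb{P}$ is \emph{$(K,j,E)$-separating} if, for every $x \in \kappa \setminus E$, one of the following holds:
\begin{enumerate}
	\item[$(1)$] $K \times \{ x \}$ is disjoint from $\dom q$;
	\item[$(2)$] $K \times \{ x \} \subseteq \dom q$, and $q(\alpha,x) \ne j$ for at most one $\alpha \in K$.
\end{enumerate}
\end{definition}

\begin{remark}\label{remark:separating}
(1) Every condition $q$ is $(K,j,E)$-separating for the finite set
\begin{displaymath}
	E \, \defeq \, \{ x \in \kappa \mid \exists \alpha \in K \colon \, (\alpha,x) \in \dom q \} .
\end{displaymath}

(2) Let $q$ be $(K,j,E)$-separating and let $Z \subseteq \kappa$ be finite. Extend $q$ by giving the value $j$ to all pairs in $(K \times (Z \setminus E)) \setminus \dom q$. The resulting condition forces that no point of $Z \setminus E$ belongs to two of the sets $\{ x \in \kappa \mid \dot{c}_{\alpha}(x) \ne j \}$ $(\alpha \in K)$.
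\end{remark}

To evaluate a name one has to extend a condition, and one has no control over the values that this puts on the functions $c_{\alpha}$. However, for a suitable $K$, each single evaluation affects only one of the $c_{\alpha}$ with $\alpha \in K$, and the others can be filled in afterwards.

\begin{prop}\label{proposition:separation}
For each $\alpha < \kappa^{++}$, let $p_{\alpha} \in \mathbb{P}$, let $n_{\alpha} \geq 1$ and $j_{\alpha} \geq 0$ be integers, and let $\mathscr{D}_{\alpha}$ be a family of at most $\kappa$ sets, each open dense below $p_{\alpha}$. Then there exist integers $n,j$ and a subset $K \subseteq \kappa^{++}$ with $\vert K \vert = 4n$ such that
\begin{enumerate}
	\item[$(1)$] $n_{\alpha} = n$ and $j_{\alpha} = j$ for all $\alpha \in K$,
	\item[$(2)$] $p \defeq \bigcup_{\alpha \in K} p_{\alpha}$ is a condition, and
	\item[$(3)$] for every finite $E \subseteq \kappa$ and every $D \in \bigcup_{\alpha \in K} \mathscr{D}_{\alpha}$, each $(K,j,E)$-separating condition $q \leq p$ has a $(K,j,E)$-separating extension in $D$.
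\end{enumerate}
\end{prop}

\begin{proof}
For $\alpha < \kappa^{++}$ and $D \in \mathscr{D}_{\alpha}$, choose an antichain $\mathcal{A}_{\alpha,D} \subseteq D$ that is maximal below $p_{\alpha}$. These antichains are countable, whence
\begin{displaymath}
	S_{\alpha} \, \defeq \, \{ \beta < \lambda \mid \exists D \in \mathscr{D}_{\alpha} \ \exists a \in \mathcal{A}_{\alpha,D} \ \exists x \in \kappa \colon \, (\beta,x) \in \dom a \}
\end{displaymath}
has cardinality at most $\kappa$. The cardinal $\kappa^{++}$ is regular and uncountable. By the $\Delta$-system lemma for finite sets and the pigeonhole principle, there are integers $n,j$ and a set $I \subseteq \kappa^{++}$ of cardinality $\kappa^{++}$ such that $(n_{\alpha},j_{\alpha}) = (n,j)$ for all $\alpha \in I$, the domains of the $p_{\alpha}$ $(\alpha \in I)$ form a $\Delta$-system, and these conditions all agree on its root. Apply Lemma~\ref{lemma:free} with $k = 4n$ to obtain $K \subseteq I$. Then~(1) and~(2) hold.

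To verify~(3), let $\alpha \in K$, let $D \in \mathscr{D}_{\alpha}$, and let $q \leq p$ be $(K,j,E)$-separating. Since $q \leq p_{\alpha}$, some $a \in \mathcal{A}_{\alpha,D}$ is compatible with $q$. Put
\begin{displaymath}
	N \, \defeq \, \{ x \in \kappa \setminus E \mid (\alpha,x) \in \dom a \setminus \dom q \} .
\end{displaymath}
As $q$ is separating, $K \times N$ is disjoint from $\dom q$. By the choice of $K$, the set $(K \setminus \{ \alpha \}) \times \kappa$ is disjoint from $\dom a$. We may therefore extend $q \cup a$ to a condition $r$ by giving the value $j$ to all pairs in $(K \setminus \{ \alpha \}) \times N$. Then $r \in D$, because $r \leq a$. For $x \in N$, alternative~(2) of Definition~\ref{definition:separating} holds for $r$. For $x \in \kappa \setminus (E \cup N)$, the restrictions of $r$ and $q$ to $K \times \{ x \}$ are equal. Thus $r$ is $(K,j,E)$-separating.
\end{proof}

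\section{Generic thickness}\label{section:main}

We are ready to state and prove our main theorem.

\begin{thm}\label{theorem:main}
Let $\lambda \geq \aleph_{2}$ be a cardinal. After adding $\lambda$ Cohen reals, the following holds. If an amenable group acts on an infinite set $X$ with $\vert X \vert^{+} < \lambda$, then $X$ admits a partition $(A_{j})_{j \in \mathbb{N}}$ into thick sets, and there are at least $2^{\mathfrak{c}}$ invariant means on $X$.
\end{thm}

\begin{proof}
The second assertion follows from the first by Lemmas~\ref{lemma:thick} and~\ref{lemma:many}. Suppose that the first is not forced. Replacing an amenable group by its image in $\Sym(X)$ affects neither amenability nor thickness, and cardinals are preserved. So there are an infinite cardinal $\kappa$ with $\kappa^{++} \leq \lambda$, a condition $p_{\ast}$ in the associated forcing $\mathbb{P}$, and a name $\dot{G}$ such that $p_{\ast}$ forces the following: $\dot{G}$ is an amenable subgroup of $\Sym(\kappa)$, and $\kappa$ has no partition into a sequence of thick sets.

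Let $\alpha < \kappa^{++}$. Then $p_{\ast}$ forces that one of the fibres of $\dot{c}_{\alpha}$ is not thick. Accordingly, we choose a condition $p_{\alpha} \leq p_{\ast}$, integers $j_{\alpha} \geq 0$ and $n_{\alpha} \geq 1$, and names $\dot{f}_{\alpha,1},\ldots,\dot{f}_{\alpha,n_{\alpha}}$ such that
\begin{equation}\tag{$\ast$}\label{cover}
	p_{\alpha} \ \Vdash \ \dot{f}_{\alpha,1},\ldots,\dot{f}_{\alpha,n_{\alpha}} \in \dot{G} \ \text{ and } \ \kappa = \bigcup\nolimits_{l=1}^{n_{\alpha}} \dot{f}_{\alpha,l}^{-1}\dot{B}_{\alpha} ,
\end{equation}
where $\dot{B}_{\alpha}$ names the set $\{ x \in \kappa \mid c_{\alpha}(x) \ne j_{\alpha} \}$. Let $\mathscr{D}_{\alpha}$ consist of the sets
\begin{displaymath}
	\left\{ q \leq p_{\alpha} \, \middle\vert \, \exists z \in \kappa \colon \ q \Vdash \dot{f}_{\alpha,l}^{\,s}(x) = z \right\} \qquad (1 \leq l \leq n_{\alpha}, \ s \in \{ -1,1 \}, \ x \in \kappa) .
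\end{displaymath}
There are at most $\kappa$ of them, and each is open dense below $p_{\alpha}$. Let $n$, $j$, $K$ and $p$ be as provided by Proposition~\ref{proposition:separation}.

By~\eqref{cover}, the condition $p$ forces the hypotheses of Proposition~\ref{proposition:overlap}. The finite set $W$ supplied by that proposition consists of values of group words in the elements $f_{\alpha,l}$. For a group word $w$ in the letters $(\alpha,l) \in K \times \{ 1,\ldots,n \}$, let $\dot{w}$ name the permutation obtained by substituting $f_{\alpha,l}$ for $(\alpha,l)$. Finite sets of words belong to the ground model. Hence there are a condition $q_{0} \leq p$ and a finite set $\mathcal{W}$ of words such that
\begin{equation}\tag{$\ast\ast$}\label{words}
	q_{0} \ \Vdash \ \{ \dot{w} \mid w \in \mathcal{W} \} \text{ has the property stated in Proposition~\ref{proposition:overlap}.}
\end{equation}
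By Remark~\ref{remark:separating}(1), there is a finite set $E \subseteq \kappa$ such that $q_{0}$ is $(K,j,E)$-separating. Fix a finite set $Y \subseteq \kappa$ with $\vert Y \vert > 4n\vert E \vert$.

We now evaluate $\dot{w}(y)$ for all $w \in \mathcal{W}$ and $y \in Y$, one pair after another, reading each word from right to left. At each step we have a $(K,j,E)$-separating condition below $q_{0}$ which decides the point $x \in \kappa$ reached so far, and we have to decide $\dot{f}_{\alpha,l}^{\,s}(x)$ for the next letter. By Proposition~\ref{proposition:separation}(3), a $(K,j,E)$-separating extension does so. After finitely many steps we arrive at a $(K,j,E)$-separating condition $q_{1} \leq q_{0}$ and a finite set $Z \subseteq \kappa$ with
\begin{displaymath}
	q_{1} \ \Vdash \ \{ \dot{w}(y) \mid w \in \mathcal{W}, \, y \in Y \} = Z .
\end{displaymath}
According to Remark~\ref{remark:separating}(2), some extension of $q_{1}$ forces that no point of $Z \setminus E$ belongs to two of the sets $\dot{B}_{\alpha}$ $(\alpha \in K)$. This contradicts~\eqref{words}.
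\end{proof}

To pass from Theorem~\ref{theorem:main} to independence, we need the result of Yang and Foreman mentioned in the introduction. We include a short proof of a version in which the invariant mean is two-valued.

\begin{prop}[cf.~\cite{Yang,Foreman94}]\label{proposition:ch}
Assume the continuum hypothesis. There is a locally finite subgroup of $\Sym(\mathbb{N})$ with exactly one invariant mean on $\mathbb{N}$, and this mean takes only the values $0$ and $1$ on sets.
\end{prop}

\begin{proof}
Write $A \subseteq^{\ast} B$ if $A \setminus B$ is finite, and enumerate the subsets of $\mathbb{N}$ as $(A_{\alpha})_{\alpha < \omega_{1}}$. We choose infinite, co-infinite sets $N_{\alpha} \subseteq \mathbb{N}$ $(\alpha < \omega_{1})$, increasing with respect to $\subseteq^{\ast}$, such that $N_{\alpha} \subseteq N_{\alpha+1}$, the set $N_{\alpha+1} \setminus N_{\alpha}$ is infinite, and $N_{\alpha+1}$ contains $A_{\alpha}$ or its complement. At a successor step, let $\mathbb{N} \setminus N_{\alpha+1}$ be an infinite subset of $\mathbb{N} \setminus N_{\alpha}$, with infinite relative complement, on which $\chi_{A_{\alpha}}$ is constant. At a limit step, take the complement of an infinite set that is almost disjoint from the countably many earlier sets.

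Let $\sigma_{\alpha}$ be an involution exchanging $N_{\alpha}$ with $N_{\alpha+1} \setminus N_{\alpha}$ and fixing all other points. Let $G$ be generated by the $\sigma_{\alpha}$ and the normal subgroup $G_{0} \leq \Sym(\mathbb{N})$ of finitely supported permutations. Consider the group $H$ generated by finitely many $\sigma_{\beta}$ with $\beta < \alpha$. Up to finite sets, the elements of $H$ are supported in $N_{\alpha}$ and those of $\sigma_{\alpha}H\sigma_{\alpha}$ are supported outside $N_{\alpha}$. These two groups therefore commute modulo $G_{0}$. So, if the image of $H$ in $G/G_{0}$ has finite order $r$, then that of $\langle H,\sigma_{\alpha} \rangle$ has order at most $2r^{2}$. By induction on the number of generators, $G/G_{0}$ is locally finite. Since $G_{0}$ is locally finite too, so is $G$.

In particular, $G$ has an invariant mean. For any such mean $m$ we have $m(N_{\alpha+1}) = 2m(N_{\alpha})$, thus $2^{k}m(N_{\alpha}) = m(N_{\alpha+k}) \leq 1$ for all $k \in \mathbb{N}$, and so $m(N_{\alpha}) = 0$. Consequently, $m(A_{\alpha}) = 0$ if $A_{\alpha} \subseteq N_{\alpha+1}$, and $m(A_{\alpha}) = 1$ otherwise. This determines $m$.
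\end{proof}

Together, Theorem~\ref{theorem:main} and Proposition~\ref{proposition:ch} settle Problem~\ref{problem}.

\begin{cor}\label{corollary:independence}
If ZFC is consistent, then each of the following is consistent with ZFC.
\begin{enumerate}
	\item[$(1)$] Some amenable subgroup of $\Sym(\mathbb{N})$ has a unique invariant mean on $\mathbb{N}$.
	\item[$(2)$] Every action of an amenable group on $\mathbb{N}$ has exactly $2^{\mathfrak{c}}$ invariant means.
	\item[$(3)$] $\mathfrak{c} = \aleph_{\omega_{1}}$, and no action of an amenable group on an infinite set of cardinality less than $\mathfrak{c}$ has a unique invariant mean.
\end{enumerate}
In particular, statement~$(1)$ is independent of ZFC.
\end{cor}

\begin{proof}
Statement~(1) holds under the continuum hypothesis, by Proposition~\ref{proposition:ch}. For~(2), apply Theorem~\ref{theorem:main} with $\lambda = \aleph_{2}$, and note that there are no more than $2^{\mathfrak{c}}$ linear forms on $\ell^{\infty}(\mathbb{N})$. For~(3), add $\lambda = \aleph_{\omega_{1}}$ Cohen reals to a model of the generalized continuum hypothesis. Then $\mathfrak{c} = \lambda$ in the extension, and $\vert X \vert < \lambda$ implies $\vert X \vert^{+} < \lambda$.
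\end{proof}

Let us turn to unitary representations. Here the image of a vector can only be decided approximately, but Proposition~\ref{proposition:overlap.unitary} leaves enough room for the errors.

\begin{thm}\label{theorem:unitary}
Let $\lambda \geq \aleph_{2}$ be a cardinal. After adding $\lambda$ Cohen reals, the following holds. If $X$ is an infinite set with $\vert X \vert^{+} < \lambda$ and $G$ is an amenable group of unitary operators on $\ell^{2}(X)$, then there are a partition $(A_{j})_{j \in \mathbb{N}}$ of $X$ and invariant states $\phi_{j}$ with $\phi_{j}(P_{A_{j}}) = 1$ for all $j \in \mathbb{N}$. Hence there are at least $2^{\mathfrak{c}}$ invariant states on $\mathrm{B}(\ell^{2}(X))$.
\end{thm}

\begin{proof}
By Lemma~\ref{lemma:many}, only the first assertion needs proof. Suppose that $p_{\ast} \in \mathbb{P}$ forces $\dot{G}$ to be a counterexample on $X = \kappa$, where $\kappa^{++} \leq \lambda$. For each $\alpha < \kappa^{++}$, we apply Lemma~\ref{lemma:states} to a fibre of $c_{\alpha}$ that carries no invariant state. This gives $p_{\alpha} \leq p_{\ast}$, integers $j_{\alpha}$ and $n_{\alpha}$, and names $\dot{f}_{\alpha,l}$ such that
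\begin{displaymath}
	p_{\alpha} \ \Vdash \ \dot{f}_{\alpha,1},\ldots,\dot{f}_{\alpha,n_{\alpha}} \in \dot{G} \ \text{ and } \ \sum\nolimits_{l=1}^{n_{\alpha}} \dot{f}_{\alpha,l}^{\ast}P_{\dot{B}_{\alpha}}\dot{f}_{\alpha,l} \geq 1 ,
\end{displaymath}
where again $\dot{B}_{\alpha}$ names $\{ x \in \kappa \mid c_{\alpha}(x) \ne j_{\alpha} \}$. The set $Q$ of finitely supported functions from $\kappa$ to $\mathbb{Q} + i\mathbb{Q}$ has cardinality $\kappa$, and it is dense in $\ell^{2}(\kappa)$ in the extension. Let $\mathscr{D}_{\alpha}$ consist of the sets
\begin{displaymath}
	\left\{ q \leq p_{\alpha} \, \middle\vert \, \exists \eta \in Q \colon \ q \Vdash \Vert \dot{f}_{\alpha,l}^{\,s}\xi - \eta \Vert < \epsilon \right\} ,
\end{displaymath}
where $1 \leq l \leq n_{\alpha}$, $s \in \{ -1,1 \}$, $\xi \in Q$, and $\epsilon > 0$ is rational. They are open dense below $p_{\alpha}$, and we obtain $n$, $j$, $K$ and $p$ from Proposition~\ref{proposition:separation}.

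As before, there are $q_{0} \leq p$ and a finite set $\mathcal{W}$ of group words in the letters from $K \times \{ 1,\ldots,n \}$ such that $q_{0}$ forces $\{ \dot{w} \mid w \in \mathcal{W} \}$ to have the property stated in Proposition~\ref{proposition:overlap.unitary}. Choose finite sets $E,Y \subseteq \kappa$ such that $q_{0}$ is $(K,j,E)$-separating and $\vert Y \vert > 8n\vert E \vert$. Let $L \geq 1$ bound the lengths of the words in $\mathcal{W}$, and fix a rational $\epsilon > 0$ with $(L\epsilon)^{2} \leq \tfrac{1}{8n}$.

For $w \in \mathcal{W}$ and $y \in Y$, we start from $\delta_{y}$ and read $w$ from right to left. At each letter we use Proposition~\ref{proposition:separation}(3) to approximate the image of the current vector to within $\epsilon$ by a member of $Q$. The operators involved are isometries, so the errors at most add up. This yields a $(K,j,E)$-separating condition $q_{1} \leq q_{0}$ and vectors $\eta_{w,y} \in Q$ with
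\begin{displaymath}
	q_{1} \ \Vdash \ \Vert \dot{w}\delta_{y} - \eta_{w,y} \Vert \leq L\epsilon \qquad (w \in \mathcal{W}, \, y \in Y) .
\end{displaymath}
Let $Z$ be the union of the supports of the $\eta_{w,y}$. Then $Z$ is finite, and $q_{1}$ forces that $\Vert P_{\kappa \setminus Z}\dot{w}\delta_{y} \Vert^{2} \leq \tfrac{1}{8n}$ for all $w \in \mathcal{W}$ and $y \in Y$. Hence $q_{1}$ forces that some point of $Z \setminus E$ belongs to two of the sets $\dot{B}_{\alpha}$ $(\alpha \in K)$. This is incompatible with Remark~\ref{remark:separating}(2).
\end{proof}

\begin{cor}\label{corollary:unitary}
If ZFC is consistent, then it neither proves nor refutes the existence of an amenable group of unitary operators on $\ell^{2}(\mathbb{N})$ with a unique invariant state on $\mathrm{B}(\ell^{2}(\mathbb{N}))$.
\end{cor}

\begin{proof}
By Theorem~\ref{theorem:unitary}, there is no such group after adding $\aleph_{2}$ Cohen reals. Now assume the continuum hypothesis, and let the group from Proposition~\ref{proposition:ch} act on $\ell^{2}(\mathbb{N})$ by permuting the basis. It has an invariant state, by amenability. Any invariant state restricts to the unique invariant mean on the diagonal subalgebra $\ell^{\infty}(\mathbb{N})$, and this two-valued mean is a pure state. By the solution of the Kadison--Singer problem due to Marcus, Spielman and Srivastava~\cite{MSS}, every pure state on the diagonal subalgebra has a unique extension to a state on $\mathrm{B}(\ell^{2}(\mathbb{N}))$. So the invariant state is unique.
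\end{proof}

We end by commenting on the hypotheses of Theorem~\ref{theorem:main}.

\begin{remarks}\label{remarks:scope}
(1) The bound $\lambda \geq \aleph_{2}$ is optimal. Adding $\aleph_{1}$ Cohen reals preserves the continuum hypothesis, and with it the conclusion of Proposition~\ref{proposition:ch}.

(2) Amenability cannot be omitted. Given a non-principal ultrafilter $\mathcal{U}$ on $\mathbb{N}$, consider the group of all permutations whose support is not in $\mathcal{U}$. It preserves the mean defined by $\mathcal{U}$. Every set outside $\mathcal{U}$ has infinitely many pairwise disjoint translates under this group, so there is no other invariant mean.

(3) The restriction $\vert X \vert^{+} < \lambda$ enters through Lemma~\ref{lemma:free}. Theorem~\ref{theorem:main} shows that ZFC provides no example on a countable set, nor on a set whose cardinality is below a bound fixed in advance, such as $\aleph_{\omega_{1}}$. We do not know whether it is consistent that amenable groups have more than one invariant mean on all infinite sets at once.
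\end{remarks}

\end{document}
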